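# Complete $G_2$ Holonomy Metrics from D6-Branes in Flat Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every embedded, asymptotically conical special Lagrangian in $\mathbb C^3$, other than a plane, is the fixed locus of a circle action on a complete manifold of holonomy $G_2$ with quotient $\mathbb R^6$. It follows that the $G_2$ quotient of Gukov and Tong, for any number of pairwise transverse D6-branes, has a smooth resolution carrying a complete metric of holonomy $G_2$. The M-theory circle of these metrics has bounded length.

## Introduction

Supersymmetric D6-branes are expected to become pure geometry in M-theory. For branes on a special Lagrangian $L\subset\mathbb C^3$, this geometry should be a $G_2$ manifold with a circle action, whose quotient is $\mathbb R^6$ and whose fixed locus is $L$. Atiyah and Witten [2] recognised such a structure in the three asymptotically conical metrics of [3]. Gukov and Tong [1] started from the branes instead. To $N$ special Lagrangian planes they attached a seven-dimensional quotient, the Higgs branch of a mirror probe theory, and conjectured that it admits a metric of holonomy $G_2$. Their construction supplies a space but no such metric, and they tested it against a metric that was already known.

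In this paper we construct metrics. Let $L\subset \mathbb C^3$ be a non-empty, properly embedded special Lagrangian, possibly disconnected. We assume that $L$ is *asymptotically conical*. This means that, outside a compact set, it is the graph of a normal vector field over a cone $\mathcal C$ with smooth, compact, embedded link. The $k$-th derivative of this field must be $O(r^{1-\mu-k})$ for some $\mu>0$ and all $k$.

Take the circle bundle over $\mathbb R^6\setminus L$ with Chern number one on each linking sphere, and add a fixed point over each point of $L$. The result is a smooth 7-manifold $X_L$. Put $\rho=(1+|z|^2)^{1/2}$ and $s=\operatorname{dist}(z,L)$. The naive lift of the branes is

$$\bar g=g^\top+V g^\perp+V^{-1}\epsilon^2\bar\theta^2 . \tag{1}$$

Here $g^\top+g^\perp$ is the flat metric, split along and normal to $L$, and $\bar\theta$ is a connection. The function $V$ equals $1+\epsilon/2s$ near $L$ and $1$ far from it. These data are specified in the next section.

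**Theorem.** *For every sufficiently small $\epsilon>0$, the manifold $X_L$ has a complete, circle-invariant, torsion-free $G_2$-structure whose metric satisfies*

$$|g-\bar g|_{\bar g}\le C(\epsilon/\rho)^{1/4}. \tag{2}$$

*The holonomy is exactly $G_2$ unless $L$ is a plane.*

No symmetry of $L$ is required. The theorem applies to resolutions of the quotients of [1] for every $N\ge 2$ and all supersymmetric angles at which the planes are pairwise transverse. It describes branes at small, finite string coupling. We do not claim that the singular quotients have conical $G_2$ metrics, which would be a statement about infinite coupling.

The idea of lifting a curved brane by a family of Taub–NUT spaces is described in [4], and the two-plane cone is studied in [5]. The closest existence theorem is that of Foscolo, Haskins and Nordström [6]. It treats non-trivial circle bundles over asymptotically conical Calabi–Yau 3-folds, so it has no D6-branes and gives nothing over $\mathbb C^3$. Those authors propose allowing Dirac singularities along a compact special Lagrangian. In the metrics of [7], including the most recent ones, the circle does not degenerate at infinity. To our knowledge, no general existence theorem with non-compact branes was known.

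We first solve the linearised equations, using the Poisson equation for the current of $L$ as in [8], and correct for the bending of the branes in their own field. The remaining error need not be square integrable, so Joyce's existence theorem [9], which underlies gluing along submanifolds in [10], does not apply. We keep Joyce's gauge fixing, but replace his estimates by a Morrey estimate that comes from translation invariance along the brane. The iteration and three-annulus methods that we use are due to Campanato and Simon [11].

## The D6-Brane Background

Write $z_c=y_c+ix_c$, $\omega=\sum dy_c\wedge dx_c$ and $\Omega=dz_{123}$, and let $L$ be calibrated by $\operatorname{Re}\Omega$. We denote the 4-form dual to a $G_2$-structure $\varphi$ by $\Theta(\varphi)$. Constants $C$ may depend on $L$, but not on $\epsilon$. On $\mathbb R^6\setminus L$, the notation $\sigma=O(f)$ means $|\nabla^k\sigma|\le C_ks^{-k}f$ for all $k$, in the flat metric. We fix $\kappa=1/20$.

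### The manifold

For small $c_0$, the set $\mathcal U=\{s<c_0\rho\}$ is a tubular neighbourhood of $L$. Oriented 3-manifolds are parallelisable, so $L$ has an oriented orthonormal frame $e_a$, with dual coframe $e^a$. We use coordinates $(y,x)\mapsto y+\sum x_aJe_a(y)$ on $\mathcal U$.

Since $H^2(\mathbb R^6\setminus L;\mathbb Z)\cong H^0(L;\mathbb Z)$, the circle bundle described above exists and is unique. On $\mathcal U\setminus L\simeq L\times S^2$ it is the tensor product of the Hopf bundle and a bundle on $L$. Choose a connection $\bar\theta$ that equals $\theta_H+\theta_L$ there, where $d\theta_H=\frac12\mathrm{vol}_{S^2}$ and $\theta_L$ is a connection on $L$. Because $L$ is conical at infinity, we can arrange that

$$|\nabla^ke_a|\le C_k\rho^{-k},\qquad |\nabla^kd\theta_L|\le C_k\rho^{-2-k},\qquad d\bar\theta=O(s^{-2}).$$

Completing each normal fibre by the Hopf map $\mathbb R^4\to\mathbb R^3$ defines $X=X_L$ and a proper smooth map $X\to\mathbb R^6$.

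Let $\bar h$ be $1/2s$ times a cutoff function of $s/\rho$ that is supported in $\mathcal U$ and equals one for $s\le c_0\rho/2$. In (1) we take $V=1+\epsilon\bar h$, and we split the flat metric using the tangent plane at the nearest point of $L$.

We write $TN_\epsilon$ for Taub–NUT space with potential $1+\epsilon/2s$. We write $X_r(z)$ for the preimage in $X$ of the ball of radius $r$ about $z$. Integrals on $X$ use the volume form divided by $2\pi\epsilon$. All forms on $X$ are circle-invariant.

### The field of the branes

Let $G=1/(4\pi^3|z|^4)$ be the Green function of $\mathbb R^6$.

**Lemma 1.** *Let $j\in\{1,2\}$, $0\le p<3$, $p\ne j$ and $j<q<6$. Then*

$$|z|^{j-6}*(s^{-p}\rho^{p-q})\le C\rho^{j-q}(\rho/s)^{\max(p-j,0)} .$$

*If $1<p<3$ and $1<q<6$, a form $\sigma=O(s^{-p}\rho^{p-q})$ that is closed as a current has a primitive that is $O(s^{1-p}\rho^{p-q})$.*

*Proof.* For $t\le r$, the set $\{s<t\}$ meets a ball of radius $r$ in volume at most $Ct^3r^3$. Hence

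$$\int_{|z'-z|<r}s^{-p}\le Cr^6(r+s(z))^{-p}. \tag{3}$$

Dyadic shells about $z$ of radius $r\le\rho/2$ contribute at most $C\rho^{p-q}\sum r^j(r+s)^{-p}$ to the convolution. The rest is at most $C\sum_R(R+\rho)^{j-6}R^{6-q}$, summed over dyadic $R\geq1$. This proves the bound.

The primitive is $d^*(G*\sigma)$, with the derivative placed on $G$. To check this, cut $\sigma$ off at radius $R$. The resulting error is at most $CR^{-q}$ on each compact set. The primitive is coclosed, so interior elliptic estimates bound its derivatives. ∎

For a special Lagrangian plane, let $n$ be the normal volume form. In adapted $SU(3)$ coordinates, $n=dx_{123}$ and $J^*n=dy_{123}$, where $J^*$ acts pointwise. Define

$$B(z)=2\pi\int_LG(z-y)\,n(y)\,dy,\qquad h(z)=2\pi\int_LG(z-y)\,dy,\qquad F=d^*B .$$

Then $dB=0$, because $L$ has no boundary, and so $dF=0$ away from $L$.

For a covector $k$ with tangential part $k^\top$, checking $k=dx_1$ and $k=dy_1$ gives

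$$k\wedge(\operatorname{Re}\Omega-J^*n)-\iota_kn\wedge\omega=k^\top\wedge\operatorname{Re}\Omega,$$

$$\tfrac12k\wedge\omega^2+\iota_kn\wedge\operatorname{Im}\Omega=\tfrac12k^\top\wedge\omega^2 .$$

Put $k=dG(z-y)$ and integrate over $L$. The coordinate functions are harmonic on the minimal submanifold $L$, so $\int_Lk^\top=0$. Therefore

$$F\wedge\omega+d(h\operatorname{Re}\Omega-J^*B)=0,\qquad F\wedge\operatorname{Im}\Omega=\tfrac12dh\wedge\omega^2 . \tag{4}$$

Next we find the behaviour of $B$ near $L$. Extend $n$ to be constant along normal fibres, and set $\bar B=\bar hn$ and $B'=B-\bar B$. Minimality gives $\sum\partial_i^2s=2/s+O(s\rho^{-2})$. Since $\nabla_{\nabla s}\,n=0$, it follows that

$$\Delta\bar B=2\pi n\,\delta_L+O(s^{-1}\rho^{-2}).$$

By Liouville's theorem, $-B'$ is the convolution of $G$ with the last term. Lemma 1 gives $B'=O(\rho^{-1})$. By (3), a ball of radius $r$ contributes at most $Cr$ to this convolution, so $B'$ is continuous across $L$. In particular,

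$$F=-\iota_{\nabla\bar h}n+O(s^{-1}\rho^{-1})=d\bar\theta+O(s^{-1}\rho^{-1}). \tag{5}$$

The tube $\{s=t\}$ has local area of order $t^2$, so $F-d\bar\theta$ is closed as a current. Lemma 1 now gives a connection

$$\theta=\bar\theta+A,\qquad d\theta=F,\qquad A=O(s^{-\kappa}\rho^{-1+\kappa}).$$

### The bending of the branes

Write $B'|_L=m\,\mathrm{vol}_L$. On the normal fibre through $y$, the form $\bar B$ vanishes on $T_yL$. Approaching $y$ along this fibre, dominated convergence gives

$$m(y)=2\pi\int_LG(y-y')\,n(y')(T_yL)\,dy' .$$

The last factor is the determinant of the projection from $T_yL$ to the normal space at $y'$. It vanishes to third order at $y'=y$. In polar coordinates about $y$ the integrand is therefore smooth, uniformly so after rescaling by $\rho(y)$. Hence $|\nabla^km|\le C_k\rho^{-1-k}$.

On an asymptotically conical 3-manifold, the Laplacian from weight $\lambda$ to weight $\lambda-2$ is surjective for all $\lambda>-1$ outside a discrete set [12], [13, §2.2]. Choosing $\lambda\in(1,1+\kappa)$, we solve

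$$d*du=m\,\mathrm{vol}_L,\qquad |\nabla^ku|\le C_k\rho^{1+\kappa-k}.$$

Extend $u$ to be constant along normal fibres, and multiply by the cutoff used for $\bar h$. Let $v=J\nabla u$ be the resulting Hamiltonian vector field, and put

$$W=\mathcal L_v\operatorname{Im}\Omega-B .$$

Since $\iota_v\operatorname{Im}\Omega|_L=*du$, the continuous form $W+\bar B$ restricts to zero on $L$.

By (5) and the identity $\iota_kn\wedge n=0$, we have $F\wedge W=O(s^{-2}\rho^{-1+\kappa})$. This form is closed away from $L$. It is also closed as a current. Indeed, $\bar B$ contains a factor $ds$ and so vanishes on $\{s=t\}$. For a test function $\phi$, we therefore have

$$\lim_{t\to0}\int_{s=t}\phi\,F\wedge W=\pm2\pi\int_L\phi\,(W+\bar B)=0 .$$

Lemma 1 gives a 4-form $E=O(s^{-1}\rho^{-1+\kappa})$ with $dE=F\wedge W$. By (4), the following forms are closed on $X\setminus L$:

$$\begin{aligned}\varphi_1&=\epsilon\theta\wedge\omega+(1+\epsilon h)\operatorname{Re}\Omega-\epsilon J^*B+\epsilon\mathcal L_v\operatorname{Re}\Omega,\\ \chi_1&=\tfrac12(1+\epsilon h)\omega^2-\epsilon\theta\wedge(\operatorname{Im}\Omega+\epsilon W)+\epsilon^2E .\end{aligned} \tag{6}$$

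### The approximate solution

The forms (6) need not be smooth along $L$. Near $L$ we use instead the smooth Taub–NUT structure

$$\bar\varphi=e^{123}-\sum_{\rm cyclic}e^a\wedge(\epsilon\bar\theta\wedge dx_a+V\,dx_b\wedge dx_c).$$

Let $\varphi_0$ equal $\bar\varphi$ for $s\le\epsilon$ and $\varphi_1$ for $s\ge2\epsilon$, interpolated by a cutoff function of $s/\epsilon$. Put

$$\psi_1=\varphi_1-\varphi_0,\qquad \psi_2=\chi_1-\Theta(\varphi_0).$$

**Proposition 2.** *For small $\epsilon$, the form $\varphi_0$ is a $G_2$-structure. Its metric $g_0$ satisfies $|g_0-\bar g|\le C(\epsilon/\rho)^{1-\kappa}$, and $\epsilon^{-2}g_0$ has uniformly bounded geometry. The forms $\varphi_1$ and $\chi_1$ are weakly closed on $X$. With $\rho=\rho(z)$,*

$$\int_{X_r(z)}|\psi_i|^2\le C\epsilon^4(r/\rho)^{3.9}\rho^{2.2}\qquad(r\le\rho/2), \tag{7}$$

$$\epsilon^{k+1}\big(|\nabla^kd\varphi_0|+|\nabla^kd\Theta(\varphi_0)|\big)\le C_k\,\epsilon^{0.95}\rho^{-0.85}. \tag{8}$$

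*Proof.* We begin with linear algebra on $\mathbb R\oplus\mathbb C^3$, where $e^0$ denotes the extra covector. Let $b$ lie in the span of all the forms $n$, and let $Z\in\mathfrak{sp}(6,\mathbb R)$. Put $h(b)=\langle J^*b,\operatorname{Re}\Omega\rangle$ and

$$\begin{aligned}\varphi(b,Z)&=e^0\wedge\omega+(1+h(b))\operatorname{Re}\Omega-J^*b+Z\cdot\operatorname{Re}\Omega,\\ \chi(b,Z)&=\tfrac12(1+h(b))\omega^2-e^0\wedge(\operatorname{Im}\Omega-b+Z\cdot\operatorname{Im}\Omega).\end{aligned}$$

Let $Q=\Theta(\varphi)-\chi$. For $t\ge0$, the forms $\varphi(tn,0)$ and $\chi(tn,0)$ are the standard $G_2$ forms of the coframe

$$\big((1+t)^{-1/2}e^0,\ dy_a,\ (1+t)^{1/2}dx_a\big).$$

Thus $Q(tn,0)=0$ for every $n$, and $DQ(0)$ vanishes in all $b$ directions. It vanishes in the $Z$ directions because $\Theta$ is equivariant. For $0\le t\le\frac12$ and small $b',Z$, it follows that

$$|Q(tn+b',Z)|\le C(|b'|+|Z|)(t+|b'|+|Z|).$$

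Apply this with $e^0=\epsilon\theta$, $tn=\epsilon\bar B$, $b'=\epsilon B'$ and $Z=\epsilon\nabla v$. For $s\ge\epsilon$ we obtain

$$|\Theta(\varphi_1)-\chi_1|\le C\epsilon^2s^{-1}\rho^{-1+2\kappa}.$$

Now let $\varphi_*=\varphi(\epsilon\bar B,0)$, and measure norms with its metric. This metric is (1) with $\theta$ in place of $\bar\theta$. Everywhere on $X\setminus L$ we have

$$|\epsilon V^{-1/2}A|\le C(\epsilon/\rho)^{1-\kappa},\qquad |\varphi_1-\varphi_*|\le C\epsilon\rho^{-1+\kappa}.$$

The coframe $(e^a,dx_a)$ differs from the adapted flat coframe by $O(s/\rho)$. For $s\le2\epsilon$ we therefore have

$$|\bar\varphi-\varphi_*|\le C(\epsilon/\rho)^{1-\kappa},\qquad |\chi_1-\Theta(\varphi_*)|\le C\big(V^{1/2}\epsilon+V^{-1/2}\epsilon^2s^{-1}\big)\rho^{-1+\kappa}.$$

The second bound uses $|\epsilon\theta|=V^{1/2}$ and the fact that every component of the 4-form $E$ has a normal index. These estimates show that $\varphi_0$ is a $G_2$-structure and bound $g_0-\bar g$. They also give, everywhere,

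$$|\psi_i|\le CV^{-1/2}\epsilon^2s^{-1-\kappa}\rho^{-1+3\kappa}. \tag{9}$$

The measure on $X$ pushes forward to at most $CV\,d^6z$, so (3) and (9) give (7). In particular, $\varphi_1$ and $\chi_1$ are locally square integrable. They are closed away from a submanifold of codimension four, so a cutoff argument shows that they are weakly closed.

For $s\ge\epsilon$, each derivative of the expressions above costs at most a factor $C/\epsilon$. Since $d\varphi_0=-d\psi_1$ and $d\Theta(\varphi_0)=-d\psi_2$, this gives (8) there. For $s\le\epsilon$ the torsion comes only from $de^a$ and $\epsilon\,d\theta_L$, which are at most $C/\rho$, with corresponding bounds on derivatives. The same bounds show that, at scale $\epsilon$, the metric is uniformly close in every $C^k$ norm to $\mathbb R^3\times TN_\epsilon$ or $\mathbb R^6\times S^1$. ∎

We shall use two local models on much larger scales. Let $\delta$ be small and $\epsilon\le\delta^2$.

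- Over a ball $U\subset L$ of radius at most $c_0\rho$, trivialise the bundle so that $|\theta_L|\le C/\rho$. On the region $s<3\delta\rho$, the metric $g_0$ is then within $C\delta$ of the product $U\times TN_\epsilon$.
- Over a ball of radius $\delta\rho$ on which $s\ge\delta\rho$, the metric $g_0$ is within $C\epsilon^{1/2}$ of flat $\mathbb R^6\times S^1$.

## Linear Estimates

We now study weak solutions of

$$d\xi=0,\qquad d^*(\xi-\psi)=0, \tag{10}$$

where $\xi$ and $\psi$ are forms of one fixed degree and the metric is $g_0$. Write $\mathcal D=d+d^*$.

The following *comparison* lets us pass to the local models. Suppose that an invariant metric $g'$ satisfies $|g'-g_0|\le\delta$ on an invariant open set. On that set there is a form $\eta$, closed and coclosed for $g'$, with

$$\|\xi-\eta\|_{L^2}\le C\delta\|\xi\|_{L^2}+C\|\psi\|_{L^2}. \tag{11}$$

To see this, let $\xi-\eta$ be the $g'$-orthogonal projection of $\xi$ onto the closure of $dC_c^\infty$. By (10), the $g'$-pairing of $\xi$ with any unit vector of this space is bounded by the right side of (11).

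### Small scales

**Lemma 3.** *Let $\eta$ be closed and coclosed over a ball of radius $r$ in the base of $\mathbb R^3\times TN_\epsilon$ or $\mathbb R^3\times(\mathbb R^3\times S^1)$. For concentric balls and $0<\lambda\le1$,*

$$\int_{X_{\lambda r}}|\eta|^2\le C\lambda^3\int_{X_r}|\eta|^2,$$

*where $C$ is an absolute constant.*

*Proof.* Let $y$ be the coordinate on the first factor. On a product, $\mathcal D$ is the sum of two anticommuting operators, one for each factor. For a cutoff $\phi$ pulled back from the base, this gives

$$\|\partial_y(\phi\eta)\|\le\|\mathcal D(\phi\eta)\|\le Cr^{-1}\|\eta\|.$$

Here we used $V\ge1$ to bound $|d\phi|$. The forms $\partial_y\eta$ are again closed and coclosed. Repeating the argument gives $\|\partial_y^k\eta\|_{L^2(X_{r/2})}\le Cr^{-k}\|\eta\|$ for $k\le2$.

Apply the embedding $H^2\subset L^\infty$ in three dimensions to $\eta$, regarded as a function of $y$ with values in $L^2$ of the second factor. The integral of $|\eta|^2$ over each slice $\{y=\text{const}\}$ of $X_{r/4}$ is then at most $Cr^{-3}\|\eta\|^2$. Integrating over $|y|<\lambda r$ proves the lemma. ∎

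### Large scales

At large scales some of the norm can concentrate on the branes. The next lemma controls this.

**Lemma 4.** *There is a finite-dimensional graded space $\mathcal K_t$ of square-integrable, closed and coclosed forms on $TN_t$, obtained from $\mathcal K_1$ by scaling, with the following property. Every compactly supported invariant form $f$ has an associated $f_0\in\mathcal K_t$, depending linearly on $f$, such that*

$$\|(f-f_0)/(s+t)\|_{L^2}\le C\|\mathcal Df\|_{L^2}.$$

*Proof.* By scaling, take $t=1$. Hardy's inequality on $\mathbb R^3$, applied to $|f|$, gives $\|f/(1+s)\|\le C\|\nabla f\|$. The curvature of Taub–NUT decays as $s^{-3}$, so the Weitzenböck formula gives

$$\|\nabla f\|\le\|\mathcal Df\|+C\|(1+s)^{-3/2}f\|.$$

Let $\dot H^1$ be the completion in the norm $\|\nabla f\|$. The last term is compact on $\dot H^1$. Hence $\mathcal D:\dot H^1\to L^2$ has closed range and a finite-dimensional kernel $\mathcal K_1$. The estimate follows, with $f_0$ the orthogonal projection of $f$ onto this kernel.

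It remains to show that $\mathcal K_1\subset L^2$. Write $f\in\mathcal K_1$ as $f'+\theta_H\wedge f''$, and cut off $f'$ and $f''$ near the origin. For large $s$, the flat operator $\mathcal D$ of $\mathbb R^3$ applied to either form is bounded by $C(s^{-1}|\nabla f|+s^{-2}|f|)$. It therefore lies in $s^{-1}L^2$, which is contained in $\dot H^{-1}$ by Hardy's inequality. Plancherel's theorem gives $f',f''\in L^2$. On a complete manifold, each degree component of an $L^2$ harmonic form is closed and coclosed. ∎

Consider the non-zero closed and coclosed forms on $\mathbb R^6\setminus0$ or $\mathcal C\setminus0$ that are homogeneous, with norm proportional to $r^k$ along rays. Let $\mathcal E$ be the set of exponents $2k+6$ in the first case and $2k+3$ in the second.

On a cone, the equation $\mathcal D\eta=0$ takes the form $(r\partial_r+S)\eta=0$, with $S$ self-adjoint and elliptic on the link. Thus $\mathcal E$ has no accumulation points, and every solution on an annulus is a sum of homogeneous solutions that are orthogonal on each link. If the solution has pure degree, so does each term. Indeed, the Laplacian of the link commutes with $\mathcal D$ and the grading, and on each of its eigenspaces the sum is finite.

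We also have

$$\mathcal E\cap(-1,1)=\emptyset . \tag{12}$$

On $\mathbb R^6$ the components are harmonic functions, so $k\ge0$ or $k\le-4$. On $\mathcal C$, Hodge duality reduces the question to degrees zero and one. In degree zero, $k=0$. In degree one, either $k=-1$ or the form is the differential of a homogeneous harmonic function. The latter forces $(k+1)(k+2)\ge0$. This proves (12).

For a weight $\ell\in\mathbb R$, let $M_j(\xi)$ be the integral of $|z|^\ell|\xi|^2$ over the part of $X$ where $e^j<|z|<e^{j+1}$.

**Lemma 5.** *Suppose $0<\sigma<\operatorname{dist}(-\ell,\mathcal E)$. There are constants $j_0$, $\epsilon_0$ and $C$ such that, for $j\ge j_0$ and $\epsilon\le\epsilon_0$, every solution of (10) satisfies*

$$2\cosh\sigma\;M_j(\xi)\le M_{j-1}(\xi)+M_{j+1}(\xi)+C\sum_{|i-j|\le1}M_i(\psi). \tag{13}$$

*Proof.* Otherwise there is a sequence of counterexamples with $j\to\infty$, $\epsilon\to0$ and $C\to\infty$. Rescale by $e^{-j}$. The branes then converge smoothly to $\mathcal C$, and the circle has radius $t=\epsilon e^{-j}\to0$. Normalise so that $M_0(\xi)=1$. Then $M_{-1}(\xi)+M_1(\xi)\le2\cosh\sigma$, and $\psi\to0$ in $L^2$.

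We pass to subsequences without further mention. The measures $|\xi|^2$, pushed forward to $\{e^{-1}<|z|<e^2\}$, converge weakly to a measure $\mathsf m$. We claim that

$$\mathsf m=|\eta|^2\,d^6z+|\nu|^2\,\mathrm{vol}_{\mathcal C}, \tag{14}$$

where $\eta$ and $\nu$ are finite collections of closed and coclosed forms of pure degree, on the annuli of $\mathbb R^6$ and $\mathcal C$ respectively.

Away from $\mathcal C$, write $\xi=\xi'+t\bar\theta\wedge\xi''$. By (11) and flat interior estimates, $(\xi',\xi'')$ converges in $L^2_{\rm loc}$ to a closed and coclosed pair $\eta$. Since $\eta\in L^2$ and $\mathcal C$ has codimension three, the equations extend across $\mathcal C$.

Near $\mathcal C$, let $\Pi$ be the fibrewise $L^2$ projection onto $\mathcal K_t$, which we identify isometrically with $\mathcal K_1$. We use the frame and $\theta_L$ to separate base and fibre directions, and we extend forms on a tube by zero. Then $\Pi\xi$ converges weakly to a $\mathcal K_1$-valued form $\nu$ on $\mathcal C$.

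Fix a small ball $U\subset\mathcal C$ and a small $\delta$. By (11), there are forms $\eta_\delta$ on $\{s<\delta\}\subset U\times TN_t$, closed and coclosed for the product metric, with $\limsup\|\xi-\eta_\delta\|\le C\delta$. Let $\hat\eta=\phi_1(y)\phi_2(s)\eta_\delta$, where $\phi_1,\phi_2$ are cutoffs and $\phi_2=1$ near $s=0$. The quantity

$$\|\mathcal D_U\hat\eta\|^2+\|\mathcal D_{TN}\hat\eta\|^2=\|\mathcal D\hat\eta\|^2$$

stays bounded as $t\to0$.

By Lemma 4, $\hat\eta$ is the sum of a $\mathcal K_t$-valued form and a remainder whose norm on $\{s<r\}$ is at most $C_\delta(r+t)$. Unit vectors of $\mathcal K_t$ concentrate at $s=0$ as $t\to0$. It follows that the first summand is bounded and differs from $\Pi\hat\eta$ by $o(1)$. It also follows that the remainder contributes nothing to the limiting measure on $U$.

Since $\Pi\mathcal D_{TN}=0$, we have $\mathcal D_U\Pi\hat\eta=\Pi\mathcal D\hat\eta$. This is bounded, so $\Pi\hat\eta$ converges strongly by Rellich's theorem. Call the limit $\nu_\delta$. Where $\phi_1=1$, the form $\mathcal D\hat\eta$ is supported away from $s=0$, so $\Pi\mathcal D\hat\eta\to0$. On that region $\mathcal D\nu_\delta=0$, and the part of $\lim|\eta_\delta|^2$ carried by $U$ is $|\nu_\delta|^2$.

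On the same region, $\nu_\delta$ is within $C\delta$ of $\nu$ in $L^2$, and $|\nu_\delta|^2$ is within $C\delta$ of $\mathsf m|_U$ in total variation. Letting $\delta\to0$ proves (14). The components of $\nu$ in a graded orthonormal basis of $\mathcal K_1$ have pure degree, because $\xi$ does.

By (14), the push-forward of $\mathsf m$ under $\tau=\log|z|$ is $\sum_{\lambda\in\mathcal E}c_\lambda e^{\lambda\tau}d\tau$, with all $c_\lambda\ge0$. No sphere carries mass, so the limiting masses satisfy $M_0=1$ and

$$M_{-1}+M_1\ge2\cosh\big(\operatorname{dist}(-\ell,\mathcal E)\big)>2\cosh\sigma .$$

This contradicts lower semicontinuity of mass on open sets. ∎

### A uniform inverse

Fix $\gamma=2.8$, and choose $\beta\in(2.2,2.3)$ with $-\beta\notin\mathcal E$. Put $w=\epsilon^{\gamma/2-3}\rho^{(\beta-\gamma)/2}$ and define

$$\|\xi\|_0^2=\int_X\rho^{-\beta}|\xi|^2+\sup_{z,\ \epsilon\le r\le\rho(z)/2}\rho(z)^{\gamma-\beta}r^{-\gamma}\int_{X_r(z)}|\xi|^2,$$

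$$\|\xi\|_1=\|\xi\|_0+\sup_z w(z)^{-1}\|\xi\|_{C^{1,1/2}(X_\epsilon(z))}.$$

In the Hölder norms, derivatives and distances are measured in units of $\epsilon$. The sets $X_\epsilon(z)$ have measure comparable to $\epsilon^6$. Bounded geometry and Schauder estimates therefore give

$$\|\xi\|_1\le C\|\xi\|_0+C\sup_zw(z)^{-1}\|\epsilon\mathcal D\xi\|_{C^{0,1/2}(X_\epsilon(z))}. \tag{15}$$

**Proposition 6.** *For small $\epsilon$ there is a linear operator $P$ on 3-forms such that $\xi=P\psi$ solves (10). It is bounded in both norms, uniformly in $\epsilon$.*

*Proof.* Let $a_2$ and $a_4$ be compactly supported smooth forms of degrees two and four. The pair $\xi=da_2$, $\psi=da_2+d^*a_4$ solves (10), and orthogonality gives $\|\xi\|_{L^2}\le\|\psi\|_{L^2}$. Sum (13) over $j\ge j_0$ with $\ell=\beta$, and use this $L^2$ bound on $|z|\le e^{j_0}$. Since $2\cosh\sigma>2$, we obtain

$$\int\rho^\beta|da_2|^2\le C\int\rho^\beta|da_2+d^*a_4|^2 .$$

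The map $da_2+d^*a_4\mapsto da_2$ is thus bounded on a subspace of $L^2(\rho^\beta)$. Extend it by continuity, and by zero on the orthogonal complement. Let $P$ be its transpose, acting on $L^2(\rho^{-\beta})$. Then

$$\langle P\psi,d^*a_4\rangle=0,\qquad \langle P\psi,da_2\rangle=\langle\psi,da_2\rangle .$$

By averaging, invariant test forms suffice, so these equations are (10). This controls the first term of $\|P\psi\|_0$.

For the second term, put $\Phi(r)=\int_{X_r(z)}|P\psi|^2$. For $r\le\delta\rho(z)$, the metric on $X_r(z)$ is within $C\delta$ of one of the models in Lemma 3. Near the branes we use normal coordinates on $L$, which distort balls by a bounded factor. Combining that lemma with (11) gives

$$\Phi(\lambda r)\le C_1(\lambda^3+\delta^2)\Phi(r)+C\int_{X_r(z)}|\psi|^2 .$$

Since $\gamma<3$, we can fix $\lambda$, and then $\delta$, so that $C_1(\lambda^3+\delta^2)\le\frac12\lambda^\gamma$. Iterating downwards from $\Phi(\delta\rho)\le C\rho^\beta\|\psi\|_0^2$ gives

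$$\Phi(r)\le C\rho^{\beta-\gamma}r^\gamma\|\psi\|_0^2\qquad(r\ge\epsilon).$$

Thus $P$ is bounded in $\|\cdot\|_0$. Since $\mathcal DP\psi=d^*\psi$, the bound in $\|\cdot\|_1$ follows from (15). ∎

## The $G_2$ Metric

We can now prove the theorem. Our choice of exponents gives

$$\epsilon^{0.4}\rho^{-0.3}\le\epsilon^2w\le\epsilon^{0.4}\rho^{-0.25}. \tag{16}$$

A form with $\|\xi\|_1\le C\epsilon^2$ is therefore uniformly small.

### Solving the gauge-fixed equation

By (7), we have $\|\psi_i\|_0\le C\epsilon^2$. Put

$$\xi_1=\psi_1-P\psi_1,\qquad \xi_2=P(*\psi_2),\qquad \varphi=\varphi_0+\xi_1,\qquad\chi=\Theta(\varphi_0)+*\xi_2 .$$

These forms satisfy

$$d\xi_1=-d\varphi_0,\qquad d^*\xi_1=0,\qquad d\xi_2=0,\qquad d*\xi_2=-d\Theta(\varphi_0).$$

Hence $\varphi$ and $\chi$ are smooth and closed. By (8), (15) and (16), we have $\|\xi_i\|_1\le C\epsilon^2$.

The derivative of $\Theta$ at $\varphi_0$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$ [9, §10.3]. Following Joyce, associate to a 3-form $\xi$ the function $f$ and the 1-form $\alpha$ defined by

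$$f\,\Theta(\varphi_0)+\alpha\wedge\varphi_0=*(\tfrac73\pi_1\xi+2\pi_7\xi).$$

Set

$$\mathcal N(\xi)=\xi+*\big[\Theta(\varphi+\xi)-(1+f)\chi-\alpha\wedge\varphi\big].$$

This is a smooth pointwise function of $(\xi,\xi_1,\xi_2)$. It vanishes at the origin, as does its derivative in $\xi$. Hence $\|\mathcal N(0)\|_1\le C\epsilon^2$. On the ball $\|\xi\|_1\le K\epsilon^2$, the bound (16) gives

$$\|\mathcal N(\xi)-\mathcal N(\xi')\|_1\le C(1+K)\epsilon^{0.4}\|\xi-\xi'\|_1 .$$

For a large fixed $K$ and small $\epsilon$, the map $P\mathcal N$ is a contraction of this ball. Its fixed point satisfies $d\xi=0$ and $d^*(\xi-\mathcal N(\xi))=0$. This system is overdetermined elliptic, so $\xi$ is smooth. The $G_2$-structure $\tilde\varphi=\varphi+\xi$ obeys

$$d\tilde\varphi=0,\qquad d\Theta(\tilde\varphi)=df\wedge\chi+d\alpha\wedge\varphi . \tag{17}$$

### Vanishing of the torsion

On a compact manifold, integration by parts would show that the right side of (17) vanishes. Here we must also control the boundary terms.

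For any closed $G_2$-structure, the seven-dimensional component of $d\Theta$ vanishes [14]. On 2-forms we have the identity $d\alpha\wedge\varphi_0=3*\pi_7d\alpha-*d\alpha$. Projecting (17) therefore gives

$$|df\wedge\Theta(\varphi_0)+2*\pi_7d\alpha|\le C\epsilon^{0.4}(|df|+|d\alpha|).$$

It follows that $|df|\le C|d\alpha|$, and that

$$*(d\alpha-\psi)=-d\big(\alpha\wedge\varphi+\tfrac32f\chi\big),\qquad|\psi|\le C\epsilon^{0.4}|d\alpha|, \tag{18}$$

for some 2-form $\psi$.

Let $\phi$ be a cutoff that equals one for $|z|\le R$ and zero for $|z|\ge2R$. Wedge (18) with $\phi^2d\alpha$ and integrate by parts. Since $|f|+|\alpha|\le C|\xi|$ and $\xi\in L^2(\rho^{-\beta})$, we obtain

$$\int\phi^2|d\alpha|^2\le CR^{\beta/2-1}\Big(\int_{R<|z|<2R}\phi^2|d\alpha|^2\Big)^{1/2}. \tag{19}$$

Put $M_j=M_j(d\alpha)$, with weight $\ell=0$. Then (19) gives $M_j\le Ce^{(\beta-2)j}=o(e^{j/2})$.

By (18), the pair $(d\alpha,\psi)$ solves (10). By (12), we may apply Lemma 5 with $\ell=0$ and $\sigma=3/4$. For small $\epsilon$ the terms in $\psi$ can be absorbed, leaving

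$$2\cosh(\tfrac12)\,M_j\le M_{j-1}+M_{j+1}\qquad(j\ge j_0).$$

The numbers $d_j=M_{j+1}-e^{-1/2}M_j$ thus satisfy $d_j\ge e^{1/2}d_{j-1}$. If one of them were positive, $M_j$ would grow at least as fast as $e^{j/2}$. Hence all are non-positive, and $e^{j/2}M_j$ is bounded.

The right side of (19) is now bounded by a multiple of $R^{\beta/2-5/4}$, which tends to zero. Therefore $d\alpha=0$ and $df=0$, and $\tilde\varphi$ is torsion-free.

The estimate (2) follows from Proposition 2 and (16). The metric is complete because the projection to flat $\mathbb R^6$ is proper and Lipschitz.

### The holonomy

The space $\mathbb R^6\setminus L$ is simply connected, and the circle fibre contracts near $L$. Hence $X$ is simply connected. If the holonomy is not $G_2$, it is $SU(3)$, $SU(2)$ or trivial [9, §10.2]. The space of parallel vector fields then has dimension 1, 3 or 7, so the circle fixes a unit vector in it.

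This parallel field is the gradient of a function. The derivative of that function along the circle is constant and vanishes on $L$, so the function is invariant. The time-one flow therefore descends to an isometry of $X/U(1)$ that preserves $L$ and moves every point by distance exactly one.

Suppose this happens for a sequence $\epsilon\to0$. By (2), the quotient metric is $(1+o(1))(g^\top+Vg^\perp)$. Its distance function converges locally uniformly to the Euclidean one. Indeed, paths can avoid a thin tube around $L$, and leaving a tube of radius $r$ costs at most $C(r+\sqrt{\epsilon r})$.

A subsequence of the isometries therefore converges to a Euclidean isometry with constant displacement one. This is a translation, and it maps $L$ into itself. The second fundamental form of $L$ decays at infinity, so iterating the translation shows that it vanishes. Thus $L$ is a union of planes with a common direction. Since $L$ is a single graph over a cone with embedded link, there is only one plane. This completes the proof of the theorem. ∎

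## Resolving the $G_2$ Quotient

We now return to the construction of [1]. Take $N\ge2$ pairwise transverse planes

$$L_i=\{T_iz=\zeta_i\},\qquad (T_iz)_c=\operatorname{Im}(e^{-\sqrt{-1}\,\vartheta^i_c}z_c),\qquad\sum_c\vartheta_c^i\in2\pi\mathbb Z .$$

The $3(N-2)$ D-terms of [1] say that the $N$ triplets $w_i^\dagger\vec\tau w_i+\zeta_i$ lie in the image of the injective map $(T_1,\dots,T_N)$. The Higgs branch is therefore

$$\mathcal H_\zeta=\{(z,w)\in\mathbb R^6\times\mathbb C^{2N}:\ w_i^\dagger\vec\tau w_i=T_iz-\zeta_i\}\big/U(1)^{N-1},$$

where $U(1)^{N-1}$ is the kernel of the product map $U(1)^N\to U(1)$.

Away from the planes, $\mathcal H_\zeta\to\mathbb R^6$ is the tensor product of $N$ Hopf bundles. Over the planes the circle collapses. For $\zeta=0$ the space is a cone. For generic $\zeta$ the planes meet in $\binom N2$ distinct double points. Near each of these, $\mathcal H_\zeta$ is modelled on $\mathbb C^4/U(1)$, the cone over $\mathbb{CP}^3$. The parameters $\zeta$ alone therefore do not resolve the quotient, and the branes must also recombine.

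**Corollary.** *For every such set of angles and generic $\zeta$, the space $\mathcal H_\zeta$ can be modified near its singular points to give a smooth, simply connected manifold $X$ with a complete metric of holonomy $G_2$. The end of $X$ is equivariantly homeomorphic to the end of the cone $\mathcal H_0$, and*

$$b_2(X)=0,\qquad b_3(X)=\binom{N-1}2,\qquad b_4(X)=\binom N2 .$$

*Proof.* We use Pacini's gluing theorem [13]. Take finitely many special Lagrangian planes meeting in transverse double points that satisfy Lawlor's angle condition [15]. The theorem states that small Lawlor necks can be glued in at these points to give an asymptotically conical special Lagrangian $L$ with the same asymptotic cone.

In $\mathbb C^3$ the angle condition is automatic. The three characteristic angles lie in $(0,\pi)$ and sum to $\pi$ or $2\pi$, and exchanging the planes exchanges the two cases. Pacini's solution is a graph over the embedded connected sum, small in the scale-invariant $C^1$ norm. It is therefore embedded when the necks are small. Its link is embedded because the planes are pairwise transverse, so our theorem applies to $X=X_L$.

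Outside small balls around the double points, $L$ is isotopic to $\bigcup L_i$. At infinity it is isotopic to the union of the linear planes. In both regions, circle bundles on the complement of the branes are determined by their Chern numbers on linking spheres. Isomorphisms of these bundles extend continuously over the collapsed fibres. This identifies $X$ with $\mathcal H_\zeta$ away from the singular points, and with $\mathcal H_0$ at infinity.

The fibres of $X_L\to\mathbb R^6$ are circles off $L$ and points on $L$. The Leray spectral sequence therefore gives the familiar relation (compare [1,2])

$$H^k(X_L)\cong H^{k-1}(\mathbb R^6,L)\cong\tilde H^{k-2}(L)\qquad(k\ge2). \tag{20}$$

Here $L$ consists of $N$ copies of $\mathbb R^3$ joined along the edges of a complete graph. It is the connected sum of $\binom{N-1}2$ copies of $S^1\times S^2$, with $N$ points removed. The Betti numbers follow. ∎

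## An Example

Consider the three planes $e^{2\pi ik/3}\mathbb R^3$, for $k=0,1,2$. Their quotient $\mathcal H_0$ is the cone over the flag manifold $SU(3)/U(1)^2$. The deformation discussed in [1,2] recombines two of the planes:

$$L=\big\{e^{i\vartheta}(\sin3\vartheta)^{-1/3}\hat y:\ 0<\vartheta<\tfrac\pi3,\ \hat y\in S^2\big\}\ \cup\ e^{2\pi i/3}\mathbb R^3 .$$

The two components are disjoint, so the theorem applies. By (20), $X_L$ has the Betti numbers of $\mathbb{CP}^2$, as expected from the identification in [2] with an $\mathbb R^3$ bundle over $\mathbb{CP}^2$. The metric of [3] on that bundle is asymptotically conical. Ours has volume growth $r^6$, and its M-theory circle tends to length $2\pi\epsilon$ far from the branes.

The same three planes have a second kind of resolution. If we first translate them and then recombine all three pairs, the corollary gives a complete manifold of holonomy $G_2$ with $b_2=0$, $b_3=1$ and $b_4=3$. Its boundary at infinity is again homeomorphic to the flag manifold.
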